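\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\Y}{\mathcal Y}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{defi}[thm]{Definition}
\title{Lagrangian $3$-torus fibrations and projective threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Casta\~no-Bernard and Matessi attached to a compact simple integral affine $3$-manifold with singularities a closed symplectic $6$-manifold fibred by Lagrangian tori. We prove that this symplectic manifold depends only on the affine base. When the base is polarized, we prove that it is symplectomorphic to a smooth projective threefold, the general fibre of a Gross--Siebert toric degeneration. In particular their symplectic quintic is a K\"ahler quintic, as they conjectured.
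\end{abstract}

\tableofcontents

\section{Introduction.}

An integral affine structure on a manifold $B_0$ determines a lattice $\Lambda\subset T^*B_0$, and $X(B_0)=T^*B_0/\Lambda$ is a symplectic manifold fibred by Lagrangian tori. In the picture of Strominger, Yau and Zaslow \cite{SYZ}, a Calabi-Yau manifold should be a compactification of such a bundle, with $B_0$ the complement of a discriminant locus $\Delta$ in a closed manifold $B$.

\medskip
When $B$ has dimension three and simple singularities, there are two ways to produce a closed $6$-manifold from it. The first is symplectic. Building on Gross' topological construction \cite{TMS}, Casta\~no-Bernard and Matessi \cite[Theorem 8.2]{CBM} glued Lagrangian singular fibres to the torus bundle, after thickening $\Delta$ near its negative vertices. Their construction involves infinite dimensional families of choices. The second way is algebraic. If $B$ has a polyhedral decomposition and a polarization, Gross and Siebert \cite{GS3} smooth the union of the toric varieties whose moment polytopes are the cells of $B$.

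\medskip
Do the two constructions give the same symplectic manifold? The basic case is the affine sphere of the quintic. There the manifold of \cite{CBM} is known to have the right topology, and that paper ends with the conjecture that it is symplectomorphic to a quintic with a K\"ahler form. We answer the question for every polarized base (cf.\ Theorem~\ref{main}). Thickenings are always taken small, in the sense of Example~\ref{ex:cbm}.

\medskip
\noindent\textbf{Theorem.} Let $(B,\Delta,\mathscr A)$ be a compact simple integral affine $3$-manifold with singularities whose negative vertices are straight.
\begin{itemize}
\item[(i)] All the compactifications given by \cite[Theorem 8.2]{CBM} are symplectomorphic. Denote the resulting symplectic manifold by $X(B)$.
\item[(ii)] If $B$ is the intersection complex of a real toric degeneration (Definition~\ref{def:degen}), then $X(B)$ is symplectomorphic to its general fibre, a smooth projective threefold, with a K\"ahler form in the class of the polarization.
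\item[(iii)] Such a degeneration exists whenever $B$ has a simple positive polyhedral decomposition carrying a strictly convex multivalued integral piecewise linear function.
\end{itemize}

The conjecture follows: the symplectic quintic of \cite{CBM} is symplectomorphic to any smooth quintic with a K\"ahler form in five times the hyperplane class (Corollary~\ref{cor:quintic}). For this case we write the degeneration down, so the reconstruction theorem of \cite{GS3} is not needed. The hypothesis of (iii) is preserved by the discrete Legendre transform. Hence the dual pairs of \cite{CBM} are, as symplectic manifolds, the mirror pairs of Gross and Siebert.

\medskip
The earlier comparisons that we know of are topological. Gross treats the quintic and its mirror in \cite{TMS}, and general toric degenerations are studied by Arg\"uz \cite{Ar} and by Ruddat and Zharkov \cite{RZ}. On the symplectic side, Ruan \cite{Ruan} constructs Lagrangian fibrations of K\"ahler hypersurfaces by a gradient flow. Fern\'andez de Bobadilla and Pe\l ka \cite{FP} construct fibrations by Lagrangian tori for maximal degenerations, and Evans and Mauri \cite{EM} give a local negative model with unthickened discriminant. These constructions do not identify the manifolds of \cite{CBM}. For a $2$-dimensional base, the analogue of (i) is due to Symington \cite{Sym}.

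\medskip
The idea of the proof is to forget the fibration near $\Delta$ and to keep only its symmetries: a $T^2$-action along edges and positive vertices, and an $S^1$-action near negative vertices. We show that a compactification with these symmetries is unique. This is in the spirit of Karshon and Tolman \cite{KT} for the $T^2$-actions. For the circle actions it follows Gonz\'alez \cite{Go} and McDuff \cite{McD}, who recover a $6$-manifold from the rigidity of its reduced spaces. We then deform the K\"ahler form of a degeneration until it has the same symmetries. Similar systems of torus actions are used for normal crossings in \cite{TMZ}, and the passage from the central fibre to a nearby one is Ruan's idea.

\medskip
We do not prove uniqueness among compactifications without symmetry, and we treat only degenerations with trivial gluing data. Some hypothesis such as the polarization is needed for $X(B)$ to be K\"ahler (Remark~\ref{rem:KT}).

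\medskip
In \S\ref{sec:sym} we define symmetric compactifications. We compare two of them over edges and positive vertices in \S\ref{sec:pos}, and over negative vertices in \S\ref{sec:neg}. In \S\ref{sec:degen} we introduce real toric degenerations and give the examples. In \S\ref{sec:actions} we show that their fibres are symmetric compactifications. The main theorem is deduced in \S\ref{sec:main}.

\section{Affine manifolds and symmetric compactifications.}\label{sec:sym}

Throughout, $(B,\Delta,\mathscr A)$ is a compact simple integral affine $3$-manifold with singularities \cite[Definition 3.14]{CBM}, and affine maps have integral linear part. For $O\subset B-\Delta$ open, $X(O)=T^*O/\Lambda$. Circles have length one, so an affine function on $O$ generates a circle action on $X(O)$.

We recall what is needed from the local models \cite[Examples 3.8--3.13]{CBM}. Near an edge point or a positive vertex, the single valued affine functions form, modulo constants, a lattice of rank two. A basis gives a map to $\R^2$. It embeds $\Delta$ as a segment of rational slope, or as three rays whose primitive directions generate $\Z^2$ and add up to zero. Near a negative vertex there is one such function, $x_1$, and it vanishes on $\Delta$.

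\subsection{Tubes and boxes.}

\begin{defi}\label{def:box}
A \emph{tube} is an open set $U\subset B$ without negative vertices, together with a locally trivial fibration $\pi:U\to S$ by open segments over an affine surface. We require that, off $\Delta$, $\pi$ is given by two of the three functions of an affine chart, and that $\pi$ embeds $\Delta\cap U$ as a closed graph $\Gamma\subset S$.

A \emph{box} is a compact set $C\subset B$ with continuous coordinates $x=(x_1,x_2,x_3)$ on a neighborhood, which identify $C$ with $[-\delta,\delta]\times V$. Here $V$ is a convex polygon with rational slopes. We require that:
\begin{itemize}
\item[(i)] $x$ is an affine chart on each of the sets $\pm x_1>0$, and $x_1$ vanishes on $\Delta$ and is affine off $\Delta$;
\item[(ii)] $\Delta$ meets $\partial C$ in $k\in\{0,2,3\}$ points, interior to distinct sides of $\{0\}\times V$. The primitive outward conormals $s_1,\dots,s_k$ of these sides add up to zero, and generate $\Z^2$ if $k=3$.
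\end{itemize}
The faces $x_1=\pm\delta$ are the \emph{top} and the \emph{bottom}. The others are the \emph{side faces}, and they meet along the \emph{vertical edges}.
\end{defi}

At a straight negative vertex, in the coordinates of \cite[Example 3.12]{CBM}, take $s_1=-x_3$, $s_2=-x_2$, $s_3=x_2+x_3$ and let $V$ be a triangle $\{s_i\le\epsilon_i\}$ with $\epsilon_i>0$. We call the result a \emph{standard box}.

\begin{defi}
A \emph{frame} consists of a tube $U$, finitely many disjoint boxes and a compact set $K\supset\Delta$ such that:
\begin{itemize}
\item[(F1)] $K$ is covered by $U$ and the interiors of the boxes;
\item[(F2)] $\pi|_{K\cap U}$ is proper with connected or empty fibres, and every component of $S-\Gamma$ meets $S-\pi(K)$;
\item[(F3)] $K$ meets the boundary of a box only in the interiors of side faces. Near a point of $K$ on a side face $\{s=\mathrm{const}\}$, the fibres of $\pi$ are the lines on which $x_1$ and $s$ are constant.
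\end{itemize}
\end{defi}

\begin{defi}
A \emph{symmetric compactification} for a frame is a closed symplectic $6$-manifold $X$ with a continuous map $f:X\to B$ and the following structure.
\begin{itemize}
\item[(S1)] $f^{-1}(B-K)$ is identified with $X(B-K)$, symplectically and over $B$.
\item[(S2)] Locally over $S$, the map $\pi\circ f$ is the moment map of a $T^2$-action preserving $f$. There is one non-free orbit over each point of $\Gamma$ and no other. Over an edge point, its stabilizer is a circle with non-zero weights $1,-1$. Over a vertex, it is a fixed point whose weights are the primitive directions of the three edges.
\item[(S3)] The zero section over $U-K$ extends over $K\cap U$ to a Lagrangian submanifold $L$, closed in $f^{-1}(U)$. It meets only free orbits, each at most once, and has no tangent direction in common with them.
\item[(S4)] Over a neighborhood of each box, $x_1\circ f$ generates a circle action preserving $f$. It is free away from a fixed surface, which lies in the zero level and has normal weights $1,-1$.
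\end{itemize}
\end{defi}

The fibres of $f$ over $K$ are not required to be Lagrangian.

\begin{ex}\label{ex:cbm}
Suppose that the negative vertices are straight, and let $f:X\to B$ be constructed as in \cite[Theorem 8.2]{CBM}. Let $\Delta_\blacklozenge$ be its discriminant and $D_p$ the discs over which it is not smooth. We call the thickening \emph{small} if there are disjoint standard boxes whose interiors contain the discs and the closure of the set where $\Delta_\blacklozenge$ differs from $\Delta$. In \cite{CBM} the negative model is rescaled by an arbitrarily small factor, so the thickening can be placed in any given neighborhood of the negative vertices.

Let $K=\Delta\cup\Delta_\blacklozenge\cup\bigcup D_p$, and let $U$ be a thin tube around the part of $\Delta$ outside slightly smaller boxes. This is a frame, and $X$ is a symmetric compactification for it. Indeed, over $U$ the map $f$ is smooth, with the singularities of \cite[Examples 4.2, 4.3]{CBM}; this gives (S2). The models are attached by the action-angle coordinates of smooth Lagrangian sections; this gives (S3). The negative model starts from an open subset of $\C^3$ with the circle action of weights $(1,-1,0)$ \cite[Example 5.8]{CBM}. Its total space is changed in \cite[\S7]{CBM} only by equivariant gluings, and the moment map is $x_1$; this gives (S4).
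\end{ex}

\subsection{Lifting maps of orbit spaces.}

We use the symplectic and coisotropic neighborhood theorems in their equivariant and relative forms. These hold because Moser's argument with radial primitives respects compact symmetries, and does not change a map where it is already symplectic.

\begin{lem}\label{lem:lift}
Let $M,M'$ be Hamiltonian $T$-spaces with moment maps to $S$. Assume that the actions are free, or that $T=T^2$ and the non-free orbits are as in (S2). Let $\psi:M/T\to M'/T$ be a homeomorphism over $S$. Assume that it is a diffeomorphism preserving the reduced forms on the free part, and that near each non-free orbit it lifts to an equivariant symplectomorphism.

Suppose that $M/T\to S$ is a fibre bundle with an open subbundle $E$, that both have connected fibres, and that the inclusion of fibres is surjective on $\pi_1$. Then an equivariant symplectic lift of $\psi$ over $E$ extends uniquely to $M$.
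\end{lem}

\begin{proof}
Near a free orbit, $M$ is an open subset of $T^*T\times\C^m$ and $\psi$ is a family of symplectic embeddings parametrized by the moment map $\mu$. The product lift pulls $\omega'$ back to $\omega+\beta$, where $\beta$ is a closed form on the quotient which vanishes on the levels of $\mu$. Locally $\beta=\sum dg_i\wedge d\mu_i$, and a translation by $\pm g$ makes the lift symplectic. So local lifts exist everywhere.

Two local lifts differ by translation by a map $g$ to $T$ with $\sum dg_i\wedge d\mu_i=0$, so $g$ is a smooth function of $\mu$. This also holds near a non-free orbit, since there the free part of each level is non-empty and connected. Hence the germs of lifts along a fibre of $M/T\to S$ form a covering space of that fibre. By the assumption on $\pi_1$, a section over $E$ extends uniquely.
\end{proof}

\section{Edges and positive vertices.}\label{sec:pos}

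In this section and the next, $(X,f)$ and $(X',f')$ are symmetric compactifications for the same frame. Primes refer to $X'$.

\begin{prop}\label{prop:tube}
Let $K'$ be a neighborhood of $K$. There is an equivariant symplectomorphism $\Phi:f^{-1}(U)\to f'^{-1}(U)$ over $S$ which, over each fibre of $\pi$, is the identity outside a segment contained in $K'$.
\end{prop}

\begin{proof}
Put $\mu=\pi\circ f$ and $A_s=\mu^{-1}(s)/T^2$. By (F2) there is a smooth family of compact segments $I_s\subset\pi^{-1}(s)$ which contain $K\cap\pi^{-1}(s)$ in their interiors, and which lie in $K'$ for $s$ in a neighborhood $S_1$ of $\pi(K)$. We call the two parts of $A_s$ not lying over $I_s$ its \emph{ends}. They are identified with the ends of $A'_s$.

Near a non-free orbit, $X$ is equivariantly isomorphic to $\C^3$ or to $\C^2\times T^*S^1$. With $w=z_1z_2z_3$ or $w=z_1z_2$, the map $(\mu,w)$ is a topological chart of the orbit space. So the $A_s$ form a locally trivial bundle of surfaces. They are annuli, because this holds for $s\notin\pi(K)$. By (S3), $\mu|_L$ is a submersion. Hence $L$ projects to a family of embedded arcs $l_s\subset A_s$, which join the ends and avoid the non-free orbits.

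The parts of $A_s$ and $A_s'$ over $I_s$ have the same area. To see this, close up the ends by symplectic cuts, locally over $S$. By the Duistermaat--Heckman theorem \cite{DH}, the difference of the areas is real affine on each component of $S-\Gamma$. It is continuous on $S$ and vanishes outside $\pi(K)$, so it is zero by (F2).

Call a homeomorphism $A_s\to A'_s$ \emph{admissible} if it is the identity on the ends, takes $l_s$ to $l'_s$, and is an area preserving diffeomorphism off the non-free orbit. For $s\notin\Gamma$ the admissible maps form a contractible space. This follows, after cutting along $l_s$, from Moser's argument and Smale's theorem that the diffeomorphisms of a disc fixed near the boundary form a contractible group \cite{Sm}. For $s\notin\pi(K)$ the identity is admissible. We now construct a family of admissible maps near $\Gamma$.

\medskip
First choose an equivariant symplectomorphism $\Phi_1$ over $S$ between neighborhoods of the non-free loci. To do so, subdivide $\Gamma$ into short compact edges and use the normal form at the vertices. Over an edge the non-free locus is a symplectic cylinder. The equivariant isomorphisms of its tangent and normal data over a point form a torsor under the connected group $S^1\times U(1,1)$. So the choices at the two vertices can be joined, and the neighborhood theorem gives $\Phi_1$.

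For $s$ near $\Gamma$ choose a smooth family of small discs $D_s\subset A_s-l_s$ in the domain of $\Phi_1$, which surround the non-free orbit when $s\in\Gamma$ and whose images miss $l'_s$. Consider the admissible maps which are induced by $\Phi_1$ near $D_s$. Cutting $A_s-D_s$ along $l_s$ gives an annulus. So, again by Smale and Moser, these maps form a space with contractible components, permuted simply transitively by the Dehn twists about $\partial D_s$. Choose families of such maps near the vertices. The obstruction to joining them along an edge is an integer $n$.

Let $\chi(s)$ rise from $0$ to $1$ along a short piece of that edge, over which we use the normal form $\C^2\times T^*S^1$. Let $H$ generate the rotation of $z_1$. The time one flow of $n\,\chi(\mu)H$ is the identity where $\chi$ is constant, equal to $0$ or $1$. It rotates $w$ by the angle $2\pi n\chi(s)$. Composing $\Phi_1$ with this flow or its inverse removes the obstruction.

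\medskip
By contractibility, the family extends to a family $\psi_s$ over all of $S$ which is the identity outside $S_1$. Locally over $S$, Lemma~\ref{lem:lift} gives a lift $\Phi$ which is the identity on one end. Both $\Phi(L)$ and $L'$ are Lagrangian submanifolds of the hypersurface $T^2\cdot L'$, so they are unions of its characteristics. These lie in the levels of $\mu'$ and project onto the arcs $l'_s$. As the two Lagrangians agree on one end, $\Phi(L)=L'$. Therefore $\Phi$ is the identity on the other end too, and the local lifts agree.
\end{proof}

\section{Negative vertices.}\label{sec:neg}

Over a box the reduced spaces have dimension four. We use two known results.
\begin{itemize}
\item[(G)] (Gromov \cite{Gr}; see \cite[\S9.4]{MS}.) For every compatible almost complex structure $J$ on $\PP^2$, two distinct points lie on a unique $J$-sphere of degree one. On $S^2\times S^2$, if the class of a factor is not a sum of two classes of $J$-curves, each point lies on a unique $J$-sphere in that class. These spheres are embedded, and depend smoothly on $J$ and the points.
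\item[(W)] (Wendl \cite{We}.) The group of compactly supported symplectomorphisms of $T^*T^2$ is contractible.
\end{itemize}
Let $V$ and $s_1,\dots,s_k$ be as in Definition~\ref{def:box}, and put $Q=V\times T^2\subset T^*T^2$. Dilations about a point of $V$ are conformally symplectic. Conjugating by them, we see from (W) that the group of symplectomorphisms of $Q$ supported in the interior is connected.

\subsection{Symplectic pairs of pants.}

Call a compact symplectic surface $\Sigma\subset Q$ \emph{cylindrical} if it meets $\partial Q$ exactly in its boundary, which consists of one circle over an interior point of each of the $k$ distinguished sides, and if near the $i$-th circle it is invariant under the flow of $s_i$.

Near that circle, $Q$ is the product of a cylinder with moment map $s_i$ and an annulus $A_i$. The end of $\Sigma$ is the graph of a path $s_i\mapsto\gamma_i(s_i)\in A_i$. Every such graph is symplectic, so these paths can be deformed freely. We call this \emph{bending} the end.

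\begin{lem}\label{lem:pants}
Let $\Sigma,\Sigma'$ be cylindrical surfaces which agree near $\partial Q$, and suppose that the cycle $\Sigma-\Sigma'$ is zero in $H_2(Q)=\Z$. Then a Hamiltonian diffeomorphism supported in the interior of $Q$ takes $\Sigma$ to $\Sigma'$.
\end{lem}

\begin{proof}
If $k=0$ both surfaces are empty, since $Q$ is exact. Otherwise it suffices to join them by symplectic surfaces $\Sigma_\lambda$ which are constant near $\partial Q$. Indeed, the symplectically normal velocity of such a family is the Hamiltonian vector field of a function vanishing on $\Sigma_\lambda$ and near $\partial Q$.

Suppose first that $k=3$ and $V$ is a triangle, or that $k=2$ and $V$ is a rectangle in a lattice basis. Collapsing the boundary turns $Q$ into $\PP^2$ or $S^2\times S^2$, with toric boundary $D$. The surfaces close up to symplectic surfaces $\bar\Sigma,\bar\Sigma'$, which meet $D$ orthogonally at the same points $p_i\in A_i$. Their class is that of a line or of a factor.

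Choose compatible almost complex structures $J_0$ and $J_1$ making $D\cup\bar\Sigma$ and $D\cup\bar\Sigma'$ holomorphic. Join them by a path $J_\lambda$ for which $D$ stays holomorphic. Every $J_\lambda$-curve has non-negative intersection with each component of $D$, so the class of $\bar\Sigma$ does not decompose. Thus $\bar\Sigma$ and $\bar\Sigma'$ are connected, and they are spheres by adjunction. By (G), the $J_\lambda$-spheres $\bar\Sigma_\lambda$ through $p_1,\dots,p_{k-1}$ join them. By positivity of intersections, $\bar\Sigma_\lambda$ meets $D$ transversally, at these points and at one more point $p_k(\lambda)\in A_k$. It avoids the nodes of $D$, since each node lies on a component other than the $k$-th.

Near each intersection point, $\bar\Sigma_\lambda$ is the graph in $\C\times A_i$ of a map $g_\lambda$ with $1+\Jac g_\lambda>0$. Replace $g_\lambda$ by $g_\lambda\circ r$. Here $r$ is a radial map which is zero near $0$, is the identity outside a small disc, and satisfies $0\le\Jac r\le1+\epsilon$. For small $\epsilon$ the graphs remain symplectic. They now come from cylindrical surfaces $\Sigma_\lambda\subset Q$, and for $\lambda=0,1$ we have only bent the ends.

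If the loop $p_k(\lambda)$ winds $n$ times around $A_k$, the trace of the isotopy shows that $\Sigma-\Sigma'$ is homologous to $\pm n[T^2]$. So $n=0$. By linear interpolation in the universal covers of the $A_i$, we can therefore bend the ends of all the $\Sigma_\lambda$ back to those of $\Sigma$ near $\partial Q$. For $\lambda=0,1$ the resulting paths are homotopic to the original ones with fixed endpoints, so the bending can be undone. This proves the special case.

In general, put the origin in the interior of $V$ and let $V_1$ be a slightly smaller dilate of $V$. Bend both surfaces so that they are invariant under dilations near $\partial V_1$, and extend their parts over $V_1$ as cones to $T^*T^2$. The distinguished sides of $V_1$ lie on the sides of a triangle or rectangle containing $V_1$. The special case gives a compactly supported isotopy between the extended surfaces. A small dilate of it is supported over $V_1$. The dilations also join each extended surface to its small dilate, with support over $V_1$. Concatenating the three isotopies finishes the proof.
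\end{proof}

\subsection{Filling a box.}

\begin{prop}\label{prop:box}
Let $C$ be a box and $\Phi$ a symplectomorphism between neighborhoods of $f^{-1}(\partial C)$ and $f'^{-1}(\partial C)$. Suppose that $\Phi$ is the identity near the top, the bottom and the vertical edges, and that near each side face $\{s=\mathrm{const}\}$ it preserves $x_1$ and $s$. Then the germ of $\Phi$ extends to a symplectomorphism $f^{-1}(C)\to f'^{-1}(C)$.
\end{prop}

\begin{proof}
Put $M=f^{-1}(C)$ and $\mu=x_1\circ f$, and let $\Sigma\subset M$ be the fixed surface. By (S1), (S2) and (F3), near each side face the circle action extends to a $T^2$-action, for which $\Phi$ is equivariant. All choices below are made $T^2$-invariantly there, and so that they correspond under $\Phi$ near the boundary.

\medskip
\emph{Step 1: the reduced space at level zero.} Split the normal bundle of $\Sigma$ into Hermitian line bundles $E_1\oplus E_2$ of weights $1,-1$. By the neighborhood theorem, the rotations of the two summands extend to a Hamiltonian action of a $2$-torus $G$ near $\Sigma$. Take $G$-equivariant Darboux coordinates $(z_1,z_2,\zeta)$, with $\mu=\pi(|z_1|^2-|z_2|^2)$. On $\{\mu>0\}$ the functions
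\[
\mu,\qquad \frac{\arg z_1}{2\pi},\qquad \gamma=\frac{z_1z_2}{|z_1|},\qquad\zeta
\]
are again Darboux coordinates (cf.\ \cite{GuS} and \cite[\S5]{CBM}).

Let $M^+$ be obtained from $\{\mu\ge0\}$ by letting these coordinates range freely up to $\mu=0$. This replaces $\Sigma$ by the circle bundle of $E_1$. A $G$-equivariant change of Darboux coordinates changes $\arg z_j$ and $\zeta$ by smooth functions of $(|z_1|^2,|z_2|^2,\zeta)$, and $|z_2|=|\gamma|$. So $M^+$ is a smooth symplectic manifold with corners, with a free circle action.

Choose an invariant vector field on $M^+$ lifting $\partial/\partial x_1$, which preserves $s$ near the side faces and is standard near the top and the vertical edges. Use it to pull back from the top the angle coordinate conjugate to $x_1$. We obtain an equivariant function $\theta:M^+\to\R/\Z$, which Poisson commutes with $s$ near the side faces. The flows of $\theta$ and $\mu$ give a symplectomorphism
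\begin{equation}\label{eq:triv}
M^+\cong[0,\delta]\times S^1\times Q .
\end{equation}
Do the same for $X'$. Then $\Phi$ becomes the identity near the top and the side faces. The reduced spaces at level zero are both identified with $Q$. By (S2), $\Sigma$ and $\Sigma'$ become cylindrical surfaces which agree near $\partial Q$. The normal bundle of $\Sigma$ in $Q$ is $E_1\otimes E_2$.

The lower half has a similar function $\theta^-$. At level zero, $\theta-\theta^-$ descends to a map $Q-\Sigma\to\R/\Z$. Near $\Sigma$ it differs from $\arg\gamma/2\pi$ by a continuous function. So the intersection number of $\Sigma$ with a generic disc $V\times\{\mathrm{pt}\}$ is the degree of $\theta-\theta^-$ on the boundary of the disc. This degree is the same for $X'$. Hence $\Sigma-\Sigma'$ is null-homologous, and Lemma~\ref{lem:pants} gives a symplectomorphism $\psi$ of $Q$, supported in the interior, with $\psi(\Sigma)=\Sigma'$.

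\medskip
\emph{Step 2: a neighborhood of level zero.} The functions $\theta,\theta'$ trivialize $E_1,E_1'$. The normal derivative of $\psi$, deformed to be unitary, identifies $E_1\otimes E_2$ with $E'_1\otimes E'_2$. Together they give unitary isomorphisms $E_j\to E'_j$ over $\psi|_\Sigma$, equal to $d\Phi$ near the boundary. The neighborhood theorem integrates these to a $G$-equivariant symplectomorphism $\Phi_1$ near $\Sigma$, equal to $\Phi$ near the boundary.

The map induced by $\Phi_1$ on $Q$ is a smooth symplectic embedding of a neighborhood of $\Sigma$. It agrees with $\psi$ on $\Sigma$, and the two normal derivatives are homotopic relative to the boundary. So the two germs are joined by a symplectic isotopy which is stationary on $\Sigma$ and near $\partial Q$. Such an isotopy is Hamiltonian and can be cut off. We may therefore assume that $\psi$ is induced by $\Phi_1$ near $\Sigma$.

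At level zero we then have $\Phi_1(\theta,q)=(\theta+a(q),\psi(q))$, with $a=0$ on $\Sigma$ and near $\partial Q$. Cutting off $a$ gives an equivariant map $\mu^{-1}(0)\to\mu'^{-1}(0)$ which preserves the restricted forms. It equals $\Phi_1$ near $\Sigma$ and $\Phi$ near the boundary. The coisotropic neighborhood theorem extends it to an equivariant symplectomorphism $\Phi_2$ on $\{|\mu|<\epsilon\}$, equal to $\Phi$ near the side faces.

\medskip
\emph{Step 3: the other levels.} In the trivializations \eqref{eq:triv}, $\Phi_2$ induces symplectomorphisms $\psi_c$ of $Q$ for $0<c<\epsilon$, supported in the interior. By (W), we can change and continue this path for $c\ge\epsilon/2$ so that $\psi_c$ is the identity near $c=\delta$. Now $\partial Q$ is connected and $\pi_1(\partial Q)\to\pi_1(Q)$ is onto. So Lemma~\ref{lem:lift} lifts the path to a symplectomorphism equal to $\Phi$ near the side faces. By uniqueness, the lift equals $\Phi_2$ for small $c$ and is the identity near the top. The lower half is treated in the same way.
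\end{proof}

\begin{thm}\label{thm:unique}
Two symmetric compactifications for the same frame are symplectomorphic. The symplectomorphism can be taken to be the identity over the complement of the boxes and of any given neighborhood of $K$.
\end{thm}

\begin{proof}
Apply Proposition~\ref{prop:tube} with $K'$ so small that its closure still satisfies (F1) and (F3). Extend $\Phi$ by the identity to a neighborhood of the complement of the interiors of the boxes. By (F3), a segment of a fibre of $\pi$ contained in $K'$ does not cross the boundary of a box. So $\Phi$ respects the exteriors of the boxes and satisfies the hypotheses of Proposition~\ref{prop:box}, which extends it over them.
\end{proof}

\section{Toric degenerations.}\label{sec:degen}

Let $\mathscr P$ be a decomposition of $B$ into lattice polytopes which is positive and simple in the sense of \cite[Definitions 1.54, 1.60]{GS1}. As in \cite{GS3}, cells do not intersect themselves. We write $v,e,\rho,\sigma$ for cells of dimension $0,1,2,3$, and $\tau^\circ$ for the interior of a cell $\tau$. Each cell has a normal lattice $N_\tau$, and an affine map $\pi_\tau$ from a neighborhood of $\tau$ to $N_\tau\otimes\R$. This map contracts $\tau$ to $0$ and sends the cells containing $\tau$ to the cones of a complete fan.

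The discriminant lies in the $2$-skeleton and avoids the vertices of $\mathscr P$. The set $\Delta\cap\rho$ is empty, an arc joining two sides, or a tripod with a negative vertex joining three sides. The conormals of these sides are as in Definition~\ref{def:box}(ii). A cell $e$ meets $\Delta$ in at most one point, which is an edge point or a positive vertex.

The legs of $\Delta$ may be moved inside the $2$-cells, as in \cite[Example 3.18]{CBM}, and nothing below depends on their position. In particular they can be bent near the negative vertices so that these are straight.

We attach to $\tau$ a convex piecewise linear function $\psi_\tau$ on its fan. It is zero if $\Delta\cap\tau^\circ=\varnothing$. Otherwise $\psi_\rho(p)=\max(0,p)$, while $\psi_e$ is $\max(0,p_1)$ or $\max(0,p_1,p_2)$, in a basis for which its corner locus is the local image of $\Delta$ under $\pi_e$.

Let $P_\tau$ be the projective toric variety of $\tau$ and $P_\tau^\circ$ its open orbit. Let $Y_0$ be the union of the $P_\sigma$, glued along the $P_\tau$ by the identity maps. For each $\tau$, choose a splitting of the projection to $N_\tau$ from the tangent lattice at one of its vertices. Then $p\in N_\tau$ defines a monomial $z^p$ on $Y_0$ near $P^\circ_\tau$. It is zero on the components whose cones do not contain $p$.

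\begin{defi}\label{def:degen}
A \emph{real toric degeneration} with intersection complex $(B,\mathscr P)$ is a closed analytic subspace $\Y\subset\PP^N\times\DD$, flat over the disc with coordinate $t$ and invariant under complex conjugation, which satisfies the following conditions.
\begin{itemize}
\item[(D1)] The central fibre is $Y_0$ with its standard real structure. For some $d>0$, the polytope of $\mathcal O(1)|_{P_\sigma}$ is $d\sigma$ for all $\sigma$.
\item[(D2)] There is a closed set $Z\subset Y_0$ which misses $P^\circ_\tau$ if $\psi_\tau=0$, and meets $P_e^\circ$ in one point if $\psi_e\ne0$. There are strictly convex integral piecewise linear functions $\varphi_\tau$ on the fans. Near each $y\in P^\circ_\tau$ there are a holomorphic retraction $u$ onto $P_\tau^\circ$ and holomorphic functions $z_p$, $p\in N_\tau$, which restrict on $Y_0$ to unit multiples of $z^p$. Together with $t$, they identify $\Y$ with the space given by
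\begin{equation}\label{eq:model}
z_0=1,\qquad z_pz_q=t^{a(p,q)}\,w(u)^{b(p,q)}\,z_{p+q}.
\end{equation}
Here $a(p,q)=\varphi_\tau(p)+\varphi_\tau(q)-\varphi_\tau(p+q)$, and $b$ is defined in the same way from $\psi_\tau$. If $y\notin Z$ then $w=1$. If $y\in Z$ then $w$ is an equation of $Z\cap P^\circ_\tau$ with $dw\neq0$.
\item[(D3)] The functions $c_{pq}$ in \eqref{eq:normal} below are positive on the positive real part of $P^\circ_\tau$.
\end{itemize}
We give $\Y$ the K\"ahler form $\omega_K=d^{-1}\omega_{FS}+i\,dt\wedge d\bar t$, where a line has Fubini-Study area one.
\end{defi}

To define $c_{pq}$, divide $z_p$ by a function of $u$ so that $z_p/z^p=1$ on $P_\tau$. We then call the system $(u,z_p)$ \emph{normalized}. The relations become
\begin{equation}\label{eq:normal}
z_pz_q=t^{a(p,q)}\,c_{pq}(u)\,z_{p+q}.
\end{equation}
The models are toric, so $\Y$ is normal. Off $Z$, the functions $z_p$ of two normalized systems have the same divisor, so their ratio is a unit equal to $1$ on $P_\tau$. Hence $c_{pq}$ is a well defined holomorphic function on $P^\circ_\tau$.

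For $t\ne0$, the fibres of the models are open subsets of $\C^3$, $\C^2\times\C^*$ or $(\C^*)^3$. So $Y_t$ is smooth for small $t\neq0$.

\subsection{Examples.}

\begin{ex}[The quintic]\label{ex:quintic}
Let $n_1,\dots,n_4$ be the standard basis of the dual of $\Z^4$ and $n_0=-\sum n_i$. The base of \cite[Example 3.17]{CBM} is the boundary $B$ of the simplex $\Xi=\{\langle n_i,\cdot\rangle\ge-1\}$. Its chart at a lattice point $v$ is the projection along $v$.

Identify $\Xi$ with $\{0\le y_1\le\dots\le y_4\le5\}$. The hyperplanes $y_i\in\Z$ and $y_i-y_j\in\Z$ cut $B$ into unimodular simplices, and give on each $2$-face the triangulation used in \cite{CBM}. Call this decomposition $\mathscr P$. It is induced by a convex integral piecewise linear function $h_0$. Put $h(0)=0$, and $h=h_0+\text{const}$ on $B$, with a large integer constant. Then $h$ extends to a strictly convex function on the triangulation of $\Xi$ by the cones over $\mathscr P$.

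Let $\mathcal P$ be the closure of the family of tori given by $\vartheta_m=t^{h(m)}z^m$, where the $\vartheta_m$ are homogeneous coordinates indexed by $m\in\Xi\cap\Z^4$. This is the Mumford degeneration of $(\PP^4,\mathcal O(5))$. Define
\[
\Y=\Big\{\vartheta_0=t\sum_{m\ne0}\vartheta_m\Big\}\subset\mathcal P .
\]
Its central fibre is $Y_0$, with $d=1$, and the other fibres are quintics.

To check (D2), let $v$ be a vertex of $\tau$. Write $\Z^4$ as the sum of the tangent lattice of $\tau$, of $\Z v$ and of $N_\tau$. Put $\psi(p)=\max_i(-\langle n_i,p\rangle)$, where $i$ runs over the facets containing $\tau$. A lattice point of the tangent cone of $\Xi$ along $\tau$ is uniquely the sum of a vector tangent to $\tau$, a vector $p-\psi(p)v$, and a non-negative multiple of $-v$. The corresponding monomials are functions of $u\in P_\tau^\circ$, functions $z_p$, and powers of $s=\vartheta_0/\vartheta_v$. Near $\tau$ the function $h$ is linear in the direction $-v$. So $\mathcal P$ is given near $P_\tau^\circ$ by
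\[
z_pz_q=t^{a'(p,q)}s^{b'(p,q)}z_{p+q},\qquad b'(p,q)=\psi(p)+\psi(q)-\psi(p+q).
\]
Here $a'\ge0$, with equality exactly when $p$ and $q$ lie in one cone.

The equation of $\Y$ is $s=tF$, where $F$ restricts to $1+u_1+\dots+u_{\dim\tau}$ on $P_\tau^\circ$. Where $F\ne0$, replace $s$ by $s/F$ and $z_p$ by $z_p/F^{\psi(p)}$. This preserves the relations and gives \eqref{eq:model} with $a=a'+b'$ and $w=1$. Where $F=0$, use $w=F$ as a coordinate in place of $u_1$. In that case $\dim\tau\ge1$ and $\psi-\psi_\tau$ is linear, so we obtain \eqref{eq:model} again. Finally $c_{pq}=(F|_{P_\tau})^{b'(p,q)}$, which gives (D3).
\end{ex}

The general case is a combination of known results.

\begin{prop}\label{prop:GS}
If $(B,\mathscr P)$ carries a strictly convex multivalued integral piecewise linear function $\varphi$, it is the intersection complex of a real toric degeneration.
\end{prop}

\begin{proof}
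Take trivial gluing data and the normalized slab functions, which are sums of at most three monomials with coefficients $1$. Gross and Siebert \cite[Theorem 1.30]{GS3} construct from these a flat formal deformation of $Y_0$. In the form of \cite[Appendix A]{GHS} it is projective, with the polarization given by the cells of $\mathscr P$. The wall structure and the theta functions are obtained from the slab functions by rational operations, so the family is defined over $\R[[t]]$.

Its truncations are divisorial deformations \cite[Theorem 2.6 and \S2.2]{GS2}. This means that they are \'etale locally isomorphic to truncations of toric models. In dimension three these are the models \eqref{eq:model}, with $\varphi_\tau$ the local representatives of $\varphi$ and $Z$ the zero locus of the slab functions. The $c_{pq}$ are products of restrictions of slab functions, so (D3) holds.

The family is an $\R[[t]]$-point of a Hilbert scheme. By Artin approximation \cite{Art}, for every $n$ there is a convergent real point which agrees with it modulo $t^n$ (see also \cite{RS} for analyticity over $\C$). Ruddat \cite[Theorem 2.4 and Lemma 2.5]{Ru} proves finite determinacy for a flat family which is smooth over $t\neq0$: there is $n_0$ such that an isomorphism modulo $t^n$, $n>4n_0$, with another flat family agrees modulo $t^{n-2n_0}$ with a local analytic isomorphism. Apply this to the finitely many models \eqref{eq:model}. For large $n$, the convergent family satisfies (D1)--(D3).
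\end{proof}

\section{Torus actions on a degeneration.}\label{sec:actions}

Fix a real toric degeneration. We shrink $\DD$ when needed, and $\tau$ now denotes a cell of dimension at most two. A function or form on $\Y$ is \emph{smooth} if it is locally the restriction of a smooth one on $\PP^N\times\DD$. Norms and distances are the ambient ones. The space $\Y^*=\Y-\Sing Y_0$ is a manifold on which $t$ is a submersion. We write $Y_0^{\ge0}$ for the non-negative real part of $Y_0$. It misses $Z$, by (D3).

\subsection{Charts.}

Let $\mathcal W_\tau$ be the space defined by \eqref{eq:normal}, with $u\in P^\circ_\tau$. The torus $T_\tau=\Hom(N_\tau,U(1))$ acts on it, with weight $p$ on $z_p$. For a $2$-cell we write $\mathcal W_\rho=\{z_1z_{-1}=t^\ell c(u)\}$. To transfer these actions to $\Y$ we must patch the local systems $(u,z_p)$.

\begin{defi}
A \emph{chart} at $y\in P^\circ_\tau$ is a system of smooth functions $(u,z_p)$ satisfying \eqref{eq:normal}, where $u$ is a retraction whose differential is complex linear along $P_\tau$. It must be related to a normalized holomorphic system $(u',z_p')$ as follows:
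\begin{itemize}
\item[(i)] if $y\notin Z$, then $z_p=g_pz'_p$;
\item[(ii)] if $y\in Z$ and $\tau=\rho$, then $z_{\pm1}=g_{\pm1}z'_{\pm1}+h_{\pm1}t^\ell$;
\item[(iii)] if $y\in Z$ and $\tau=e$, then $(u,z_p)=(u',z'_p)$.
\end{itemize}
The functions $g_p,h_p$ are smooth, and $g_p=1$ on $P_\tau$.
\end{defi}

Conditions (i) and (ii) do not depend on the holomorphic system. For (i) we saw this above. For (ii), the ideal $(z_{\pm1},t^\ell)$ is intrinsic: it consists of the functions vanishing to order $\ell$ on one of the two branches of $Y_0$.

A chart is a local diffeomorphism $\Y\to\mathcal W_\tau$, and its differential along $P_\tau$ is complex linear. Indeed, in terms of finitely many generators it is the restriction of an ambient map which is the identity on $P_\tau$ and has unipotent complex linear differential there. It is locally onto because the image of $\{t\ne0\}$ is open and closed, and $\mathcal W_\tau$ is locally irreducible.

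We use three operations on charts.

\medskip
(a) \emph{Averaging off $Z$.} On $P^\circ_\tau-Z$ the $c_{pq}$ form a symmetric cocycle of units on a free abelian group. So $c_{pq}=\varepsilon_p\varepsilon_q/\varepsilon_{p+q}$ for unique units $\varepsilon_p$ equal to $1$ on a chosen basis. Given charts $(u_\alpha,z_{p,\alpha})$ and smooth weights $\chi_\alpha\geq0$ with sum one, put
\begin{equation}\label{eq:avg}
u=\sum\chi_\alpha u_\alpha,\qquad
\frac{z_p}{\varepsilon_p(u)}=\prod_\alpha\Big(\frac{z_{p,\alpha}}{\varepsilon_p(u_\alpha)}\Big)^{\chi_\alpha}.
\end{equation}
The sum is taken in toric coordinates. The product makes sense because the ratios of the terms in brackets are close to $1$. The result is a chart, since $du=\sum\chi_\alpha du_\alpha$ along $P_\tau$.

\medskip
(b) \emph{Averaging near $Z\cap P_\rho^\circ$.} Given holomorphic charts, put $z_{\pm1}=\sum\chi_\alpha z_{\pm1,\alpha}$. These functions have the form (ii), and
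\[
\tilde c:=t^{-\ell}z_1z_{-1}=g_1g_{-1}c(u')+g_1h_{-1}z'_1+g_{-1}h_1z'_{-1}+h_1h_{-1}t^\ell .
\]
So $\tilde c$ is smooth, equals $c$ on $P_\rho$, and has complex linear differential there. Choose a smooth vector field $\nu$ on $P_\rho^\circ$ with $dc(\nu)\neq0$ near $Z$. By the implicit function theorem we can add a complex multiple of $\nu$ to $\sum\chi_\alpha u_\alpha$ so that $c(u)=\tilde c$. This gives a chart.

\medskip
(c) \emph{Passing to a larger stratum.} Let $\tau'\subset\tau$, so that $T_\tau\subset T_{\tau'}$. Take a chart along $P_{\tau'}^\circ$ which is \emph{fibrewise holomorphic}: the fibres of $u$ are complex analytic, and the $z_p$ are holomorphic on them. It induces a $T_\tau$-equivariant chart at nearby points of $P_\tau^\circ$, as follows.

The function $u$ and the $z_p$ with $p$ in the cone of $\tau$ are $T_\tau$-invariant, and they restrict to coordinates on $P^\circ_\tau$. They define the new retraction. Its fibres are complex, so its differential along $P_\tau$ is complex linear. For $q\in N_\tau$, choose a lift $p\in N_{\tau'}$ in the cone of a cell containing $\tau$. Normalize $z_p$ by dividing it by a function of the new retraction, and call the result $z_q$. The ratios $z_qz_{q'}/t^{a(q,q')}z_{q+q'}$ depend only on the retraction, so they are the $c_{qq'}$. This operation is transitive and preserves holomorphic charts.

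\begin{lem}\label{lem:actions}
There are smooth actions of the tori $T_\tau$ on neighborhoods of the closed strata $P_\tau$ in $\Y$, with the following properties. Near $P_\tau^\circ$ the action is given by a chart, which commutes with conjugation near $Y_0^{\ge0}$. Near $P_{\tau'}$, for $\tau'\subset\tau$, it is the restriction of the action of $T_{\tau'}$.
\end{lem}

\begin{proof}
Averaging a holomorphic chart with its conjugate gives real holomorphic charts at all points of $Y_0^{\geq0}$. We use only these near $Y_0^{\ge0}$, with conjugation invariant weights. Choose one at each $P_v$.

Cover $P^\circ_e$ by finitely many holomorphic charts, including the two induced from its vertices. Choose a partition of unity $\chi_\alpha$ on $P_e^\circ$ such that only the induced chart is used near each end, and only one chart is used near $Z$. Apply \eqref{eq:avg} with the weights $\chi_\alpha(u)$. Thus $u$ is defined implicitly by $u=\sum\chi_\alpha(u)u_\alpha$. This equation has a unique smooth solution near $P_e^\circ$, because the $u_\alpha$ agree on $P_e$. The weights are constant on the fibres of $u$, so the chart is fibrewise holomorphic.

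By (c), these charts induce a chart along $P_\rho^\circ$ near the boundary of $P_\rho$, and it is holomorphic near $Z$. Extend it first along $Z$ by (b), and then along the rest of $P_\rho^\circ$ by (a). The charts define the required actions.
\end{proof}

\subsection{An invariant symplectic form.}

Call a smooth $2$-form $\omega$ \emph{tame} if $\omega(\eta,J\eta)\ge c|\eta|^2$ on $T\Y^*$, for some constant $c>0$.

\begin{lem}\label{lem:form}
There is a smooth $1$-form $\alpha$ such that $\omega=\omega_K+d\alpha$ is tame, is $T_\tau$-invariant near each $P_\tau$, and changes sign under conjugation near $Y_0^{\ge0}$.
\end{lem}

\begin{proof}
We treat the cells in order of increasing dimension. Suppose that $\omega$ is tame, and is already invariant near the strata of the proper faces of $\tau$. Let $I$ be the unit cube centred at the origin in the Lie algebra of $T_\tau$, and put
\[
\beta=\int_I\int_0^1\exp(\lambda\xi)^*(\iota_\xi\omega)\,d\lambda\,d\xi .
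\]
Then $d\beta=\bar\omega-\omega$, where $\bar\omega$ is the average of $\omega$. Where $\omega$ is invariant the integrand is odd in $\xi$. So $\beta$ vanishes near the boundary of $P_\tau$.

Near the remaining compact part of $P^\circ_\tau$, let $r^2$ be a smooth function comparable to the squared distance from $P_\tau$. Since the action fixes $P_\tau$, we have $|\beta|\le Cr$. The differentials of the elements of $T_\tau$ are complex linear along $P_\tau$, so $\bar\omega$ is tame for small $r$.

For any $\epsilon>0$ there is a cut-off function $\chi(r)$, equal to $1$ near $0$, with arbitrarily small support and $|r\chi'(r)|\le\epsilon$. The form
\[
\omega+d(\chi\beta)=(1-\chi)\,\omega+\chi\,\bar\omega+d\chi\wedge\beta
\]
is tame for small $\epsilon$. It is invariant near $P_\tau$, and unchanged near the strata already treated. The construction respects conjugation near $Y_0^{\geq0}$.
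\end{proof}

Near a point of $P_\tau$, the form $\omega$ has an invariant smooth primitive. Contracting it with the generators of $T_\tau$ gives a moment map which vanishes at the fixed points. This normalization makes it unique. We obtain moment maps $\mu_\tau$ to $N_\tau\otimes\R$ near the $P_\tau$. Near $P_{\tau'}$, for $\tau'\subset\tau$, the map $\mu_\tau$ is the projection of $\mu_{\tau'}$.

If $\tau\subset\sigma$, then on $P_\sigma$ near $P_\tau$ we have
\begin{equation}\label{eq:proper}
|\mu_\tau|\ge c\,\dist(\cdot,P_\tau)^2 .
\end{equation}
To see this, choose $\xi$ in the Lie algebra of $T_\tau$ which is strictly positive on the cone of $\sigma$. In a chart at a point of $P_\tau$, the flow $z_p\mapsto e^{-\lambda\langle\xi,p\rangle}z_p$ contracts $P_\sigma$ onto $P_\tau$. Up to a constant it is generated by $J'\xi$, where $J'$ is the complex structure of the chart. Near the given point $\omega$ tames $J'$ uniformly. Integrating $d\langle\mu_\tau,\xi\rangle$ along the flow gives \eqref{eq:proper} on $P^\circ_\sigma$, and hence on $P_\sigma$.

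\subsection{The components of the central fibre.}

The actions just constructed need not restrict to the toric actions on $Y_0$. The next lemma corrects this.

\begin{lem}\label{lem:comp}
There is a symplectomorphism $(P_\sigma^\circ,\omega)\to X(\sigma^\circ)$ which takes the positive real part to the zero section. Its projection $\mu_\sigma:P_\sigma^\circ\to\sigma^\circ$ satisfies $\pi_\tau\circ\mu_\sigma=\mu_\tau$ near $P_\tau$, for every proper face $\tau$. Moreover, a sequence tends to $P_\tau$ if and only if its image tends to $\tau$.
\end{lem}

\begin{proof}
On $P_\sigma$ a chart has the form $y\mapsto h(y)\cdot y$, where $h$ takes values in the complex torus of $P_\sigma$ and equals $1$ on the stratum. Replacing $h$ by $h^\lambda$, $\lambda\in[0,1]$, joins it to the identity.

Repeat the proof of Lemma~\ref{lem:actions} on $P_\sigma$ with this parameter. At vertices use $h^\lambda$. Along $P_e^\circ$ use the same weights as before, with the charts induced from the vertices near the ends and the charts $h_\alpha^\lambda$ elsewhere. Along $P_\rho^\circ$, interpolate $\log h$ between the induced chart near the boundary and the $\lambda$-th power of the given chart. We obtain compatible actions on $P_\sigma\times[0,1]$, which are toric for $\lambda=0$ and are the given ones for $\lambda=1$.

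Let $\omega_0$ be the average of $\omega_K|_{P_\sigma}$ under the compact torus of $P_\sigma$. Its moment map identifies $(P^\circ_\sigma,\omega_0)$ with $X(\sigma^\circ)$, and the lemma holds for $\omega_0$ and the toric actions. Write $\omega|_{P_\sigma}=\omega_0+d\beta$, with $\beta$ smooth and odd under conjugation near $Y_0^{\geq0}$. The form $\omega_0+d(\lambda\beta)$ on $P_\sigma\times[0,1]$ is tame on each slice. Reparametrize $\lambda$ so that all the data are constant near $0$ and $1$. The proof of Lemma~\ref{lem:form} turns this form into a closed invariant form $\tilde\omega$, tame on slices and unchanged near $\lambda=0,1$. Its moment maps $\tilde\mu_\tau$ satisfy \eqref{eq:proper} uniformly in $\lambda$.

On $P^\circ_\sigma\times[0,1]$ the kernel of $\tilde\omega$ is a line field transverse to the slices, and the $\tilde\mu_\tau$ are constant along it. By \eqref{eq:proper}, the sets $\{|\tilde\mu_\tau|<\epsilon\}$ form a basis of neighborhoods of $P_\tau\times[0,1]$, and they are invariant under its flow. So no leaf reaches the boundary of $P_\sigma$. The flow is then a symplectomorphism from $\lambda=1$ to $\lambda=0$ which intertwines the moment maps. It preserves the positive real part, because the line field is invariant under conjugation there.
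\end{proof}

\subsection{The nearby fibres.}

We say that a frame is \emph{adapted} to $\mathscr P$ if it is obtained by the following choices, made in this order.
\begin{itemize}
\item[(1)] Choose small neighborhoods $O_v$ of the vertices, disjoint from $\Delta$, whose complements in the cells are convex. Let $K_0$ be the $2$-skeleton minus the $O_v$.
\item[(2)] Around each segment $e\cap K_0$ choose a thin tube $U_e$ with projection $\pi_e$ onto a small disc, and with its ends in the $O_v$. Put $U=\bigcup U_e$.
\item[(3)] Push the sides of each $\rho$ slightly inwards, to get a polygon $V_\rho$ with corners in the $O_v$ and boundary in $U\cup\bigcup O_v$. Take thin boxes $[-\delta,\delta]\times V_\rho$, with $x_1=\pi_\rho$.
\item[(4)] Let $K$ be a small compact neighborhood of $K_0$ which meets the fibres of the tube in segments.
\end{itemize}
Conditions (F1)--(F3) hold for $K_0$, and hence for $K$.

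\begin{prop}\label{prop:fibre}
For every adapted frame in which the successive choices are small enough, and all small $t>0$, the manifold $(Y_t,\omega)$ is a symmetric compactification.
\end{prop}

\begin{proof}
\emph{The map.} We first construct a continuous map $g$ from a neighborhood of $\Sing Y_0$ in $\Y$ to $B$. We require that $g(P^\circ_\tau)\subset\tau^\circ$, and that near $P_\tau$ the map is $T_\tau$-invariant with $\pi_\tau\circ g=\mu_\tau$. Proceed by induction on $\dim\tau$. Near $\tau^\circ$, write $B$ as the product of $\tau^\circ$ and $N_\tau\otimes\R$. The second component of $g$ is prescribed. The first is already defined near the boundary of $P_\tau$, and maps $P^\circ_\tau$ into $\tau^\circ$ there, by Lemma~\ref{lem:comp} and \eqref{eq:proper}. Interpolate it with a constant, using an invariant cut-off function. By Lemma~\ref{lem:comp}, $g$ maps $P_\sigma^\circ$ into $\sigma^\circ$.

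Symplectic parallel transport along the positive $t$-axis carries any compact part of $P_\sigma^\circ$ into $Y_t$, for small $t$. It preserves the $\mu_\tau$ and commutes with the actions. We use it to define $\mu_\sigma$ on $Y_t$. Let $\chi:B\to[0,1]$ equal $1$ near the $2$-skeleton and have thin support. On the transported parts put
\[
f=\chi(\mu_\sigma)\,g+(1-\chi(\mu_\sigma))\,\mu_\sigma ,
\]
a convex combination in $\sigma$. On the rest of $Y_t$ put $f=g$. On a neighborhood of $P_\tau$ which does not depend on $\chi$, the map $f$ is $T_\tau$-invariant and $\pi_\tau\circ f=\mu_\tau$.

On $P_\sigma$, each of $g$ and $\mu_\sigma$ is close to a face $\tau$ exactly at the points close to $P_\tau$. The same then holds for their convex combinations. So for every neighborhood $W$ of $P_\tau$ there is a neighborhood of $\tau$, independent of $\chi$, whose preimage lies in $W$ for small $t$. Choose the frame so small that the preimages of $O_v$, of $U_e$ and of the boxes lie where the corresponding charts are defined and the identities above hold. Then choose $\chi$, and finally $t$.

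\medskip
\emph{The section.} Let $L\subset Y_t$ consist of the real points near $Y_0^{\ge0}$ at which $u$ and all the $z_p$ of the charts are positive. This condition is preserved by operation (c). Over compact parts of $P^\circ_\sigma$, $L$ is the transport of the positive real part. It is a closed submanifold, and it is Lagrangian because conjugation changes the sign of $\omega$ near it. In the charts it clearly has the properties listed in (S3).

\medskip
\emph{The regular part.} If the support of $\chi$ is thin enough, all points where $g$ enters the definition of $f$ are mapped close to the $2$-skeleton, hence into $K\cup\bigcup O_v$. Over the complement of this set, $f=\mu_\sigma$. Over $O_v$, the map $f=\mu_v$ is the proper moment map of a free $T^3$-action. Its fibres are connected, since it equals $\mu_\sigma$ over the points of $O_v$ away from the $2$-skeleton.

Thus over $B-K$ the map $f$ is a proper Lagrangian submersion with connected fibres. It induces the given affine structure and has the Lagrangian section $L$. Action-angle coordinates \cite{Du} give (S1), with $L$ as the zero section.

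\medskip
\emph{The non-free orbits.} Off $Z$ no $z_p$ vanishes on $Y_t$, so the actions are free there. In the chart along $P^\circ_\rho$, the circle $T_\rho$ acts freely on $Y_t$ except on the surface $z_1=z_{-1}=c(u)=0$. There $\mu_\rho=0$. The weights are $1,-1$, because $\omega$ tames the complex structure of the chart. This gives (S4).

Near the point of $Z\cap P_e$, the holomorphic chart identifies $Y_t$ with an open subset of $\C^3$ or $\C^2\times\C^*$, with the stabilizers and weights required in (S2). Inside a fixed round neighborhood of that point, the non-free orbits form three discs meeting at a fixed point, or one annulus. These curves are connected because the squared radius is a convex function of the logarithm of the modulus along them. Their boundary circles stay at a fixed distance from $P_e$. As $t\to0$ they approach the strata $P_\rho$ corresponding to the rays of $\Gamma$.

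Each curve is symplectic and rotated by $T_e$. So $\mu_e$ maps its orbit space strictly monotonically into the line of the corresponding ray, and it sends the fixed point to $0$. If the tube is thin, the boundary circles are mapped outside its base. Hence there is exactly one non-free orbit over each point of $\Gamma$. This gives (S2).
\end{proof}

\section{The compactification.}\label{sec:main}

\subsection{The main theorem.}

\begin{thm}\label{main}
Let $(B,\Delta,\mathscr A)$ be a compact simple integral affine $3$-manifold with singularities whose negative vertices are straight.
\begin{itemize}
\item[(i)] All the compactifications with small thickening given by \cite[Theorem 8.2]{CBM} are symplectomorphic. Denote the resulting symplectic manifold by $X(B)$.
\item[(ii)] If $(B,\mathscr P)$ is the intersection complex of a real toric degeneration $\Y$, then $X(B)$ is symplectomorphic to $(Y_t,\omega_K)$ for all small $t\ne0$.
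\item[(iii)] Such a degeneration exists whenever $B$ has a simple positive polyhedral decomposition carrying a strictly convex multivalued integral piecewise linear function.
\end{itemize}
\end{thm}

\begin{proof}
Given two compactifications $X$ and $X'$, construct a third, $X''$, whose thickening lies inside the boxes of both. By Example~\ref{ex:cbm}, $X$ and $X''$ are symmetric compactifications for a common frame: use the boxes of $X$, and let $K$ contain both thickenings. The same holds for $X'$ and $X''$. Theorem~\ref{thm:unique} gives (i).

For (ii), choose a compactification $X$ whose thickening lies in the open $2$-cells of $\mathscr P$. Choose an adapted frame as in Proposition~\ref{prop:fibre}, so small that the thickening lies in the interiors of the $V_\rho$ and misses the closures of the $O_v$ and of the tube. Then $X$ is a symmetric compactification for this frame too. Indeed, (S1)--(S3) follow from Example~\ref{ex:cbm}. Condition (S4) holds near the thickening by the same example. It holds along the legs of $\Delta$, because there $x_1$ generates the stabilizer of the non-free orbits, and elsewhere it is clear.

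By Theorem~\ref{thm:unique}, $X$ is symplectomorphic to $(Y_t,\omega)$ for small $t>0$. The forms $\omega$ and $\omega_K$ on $Y_t$ are cohomologous and tame the same complex structure, so they are isomorphic by Moser's theorem. Parallel transport for $\omega_K$ extends the conclusion to all small $t\neq0$.

Part (iii) is Proposition~\ref{prop:GS}.
\end{proof}

\begin{cor}\label{cor:quintic}
Let $B$ be the affine sphere of \cite[Example 3.17]{CBM}, with its discriminant placed so that the negative vertices are straight. Then $X(B)$ is symplectomorphic to every smooth quintic in $\PP^4$, with any K\"ahler form whose class is five times the hyperplane class.
\end{cor}

\begin{proof}
Apply Theorem~\ref{main}(ii) to Example~\ref{ex:quintic}, where the polarization is $\mathcal O(5)$. Smooth quintics form a connected family, and the K\"ahler forms in a given class form a convex set. So Moser's theorem gives the statement for all of them.
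\end{proof}

\begin{rem}\label{rem:KT}
Without a polarization, $X(B)$ need not be K\"ahler. Let $B$ be the quotient of $\R^3$ by the unit translations in $x_1$ and $x_3$ and by the map $(x_1,x_2,x_3)\mapsto(x_1+x_2,x_2+1,x_3)$. Then $\Delta$ is empty, and $X(B)$ is the product of the Kodaira--Thurston manifold and a $2$-torus. Its first Betti number is five.
\end{rem}

\end{document}
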